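\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\diag}{{\rm diag}\,}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]

\title{Divergence of the Rogers--Ramanujan continued fraction on the unit circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Rogers--Ramanujan continued fraction diverges at every point
of the unit circle that is not a root of unity. Together with Schur's theorem
of 1917, this determines its set of convergence completely. We obtain the same
result for the G\"ollnitz--Gordon fraction and for Ramanujan's octic fraction.
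The proof is based on an exact renormalization by monodromy matrices.
\end{abstract}
\maketitle

\section{Introduction}
We consider the Rogers--Ramanujan continued fraction
\begin{equation}\label{RR}
R(q)=1+\cfrac{q}{1+\cfrac{q^2}{1+\cfrac{q^3}{1+\dotsb}}}\,,\qquad q\in\C.
\end{equation}
It converges for $|q|<1$ and diverges for $|q|>1$, see~\cite{ABJL}. Its
behavior at roots of unity was considered by Ramanujan and determined by
I.~Schur~\cite{S}: at a primitive root of order $m$, the fraction converges if
and only if $m$ is not divisible by five. The question of what happens at the
remaining points $q=e^{2\pi ih}$, $h\notin\mathbb Q$, has been open since then.

Let $h=[0;a_1,a_2,\dots]$, and let $p_k/m_k=[0;a_1,\dots,a_k]$ be the
convergents of $h$. D.~Bowman and J.~Mc~Laughlin~\cite{BM1} proved that
$R(q)$ diverges if $a_{k+1}\ge\phi^{m_k}$ for infinitely many $k$, where $\phi$
is the golden ratio. They treated several related fractions in~\cite{BM2}.
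E.-A.~Ciolan and R.~A.~Neiss~\cite{CN} enlarged this set of divergence, but it
still has measure zero. These proofs compare $q$ with a root of unity of order
$m_k$, and the comparison loses a factor exponentially large in $m_k$. We know
of no earlier result for a set of positive measure or for a badly approximable
$h$. We also mention the papers of D.~Lubinsky~\cite{L} and
V.~I.~Buslaev~\cite{Bu} on the fraction with partial numerators $\lambda q^n$,
where $|q|=1$ and $|\lambda|<1$. The fraction~\eqref{RR} lies on the boundary
of the region they studied.

In this paper we answer the question for all irrational $h$. We use the
monodromization method of V.~S.~Buslaev and A.~Fedotov~\cite{BF} in the form in
which it was applied to the Harper equation in~\cite{F}. One extends a
recurrence relation to a difference equation with periodic coefficients,
constructs its entire solutions of slow growth, and replaces the equation by
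the one defined by their monodromy matrix. This changes the frequency $h$ to
the fractional part of $1/h$. From~\cite{F} we borrow this scheme, the
construction of solutions as contour integrals of a trigonometric analog of the
Gamma function, and the use of complex conjugation to constrain the monodromy
matrix. An exact renormalization formula for matrix products, with a monodromy
matrix of the same form as the input matrix, was found for the Maryland model
in~\cite{FS}. Integrals like ours are also known as state integrals, and their
role as modular cocycles for $q$-difference equations is discussed
in~\cite{GK,GW}.

The new point is that, for~\eqref{RR}, the fundamental solution is
\emph{unitary on the imaginary axis}. The maximum principle then controls it
uniformly in $h$, and the errors made in successive renormalizations decay
geometrically. No arithmetic condition on $h$ is needed.

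Below, $e(z)=e^{2\pi iz}$, and for $z\in\C$ we write $x=\re z$, $y=\im z$. All
matrices are $2\times2$, $\|\cdot\|$ is the operator norm, and
$J=\diag(1,-1)$. The symbols ${}^t$ and ${}^*$ denote transposition and
Hermitian conjugation. For an entire matrix function $F$, we put
$F^\sharp(z)=F(-\bar z)^*$; this is again an entire function. Finally,
\[
\chi(T)=\|T\|\,\|T^{-1}\|=\|T\|^2/|\det T|
\]
is the condition number of $T$. It is submultiplicative. It does not change
under inversion, complex conjugation or multiplication by unitary matrices.

\section{Main results}
\subsection{Divergence}
We study the more general continued fraction of Ramanujan
\begin{equation}\label{C}
C(q,\lambda,b)=1+b+\cfrac{\lambda q}{1+bq+\cfrac{\lambda q^2}{1+bq^2+\dotsb}}\,,
\end{equation}
so that $R(q)=C(q,1,0)$. Its approximants are $C_n=P_n/Q_n$, where $P_n$ and
$Q_n$ satisfy
\begin{equation}\label{rec}
X_n=(1+bq^n)X_{n-1}+\lambda q^nX_{n-2},\qquad n\ge1,
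\end{equation}
with $P_{-1}=1$, $P_0=1+b$, $Q_{-1}=0$ and $Q_0=1$. We put
\[
T_n=\begin{pmatrix}P_{n-1}&Q_{n-1}\\ P_{n-2}&Q_{n-2}\end{pmatrix},\qquad
S_n(v)=\frac{P_n+vP_{n-1}}{Q_n+vQ_{n-1}}.
\]
Let $d$ be the chordal distance on the Riemann sphere. Following~\cite{J}, one
says that the fraction \emph{converges in the general sense} if there are
sequences $v_n$ and $v_n'$ such that $\liminf d(v_n,v_n')>0$ and the sequences
$S_n(v_n)$ and $S_n(v_n')$ have a common limit. Ordinary convergence, even to
$\infty$, implies this property: one takes $v_n=0$ and $v_n'=\infty$.

\begin{theorem}\label{th:RR}
Let $|q|=1$, and assume that $q$ is not a root of unity. Then $R(q)$ does not
converge, even in the general sense, and its approximants have infinitely many
limit points.
\end{theorem}
\noindent In view of the classical results recalled above, we get
\begin{Cor}
The fraction $R(q)$ converges if and only if either $|q|<1$, or $q$ is a root
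of unity whose order is not divisible by five.
\end{Cor}
\noindent Theorem~\ref{th:RR} is a special case of
\begin{theorem}\label{th:C}
Let $q$ be as in Theorem~\ref{th:RR}. Assume that
\[
\lambda\ge1,\qquad |b|^2\le\lambda,\qquad (\lambda,b)\ne(1,-1),
\]
and that either $b$ is real or $b^2/q>0$. Then the conclusions of
Theorem~\ref{th:RR} hold for $C(q,\lambda,b)$.
\end{theorem}
\noindent This theorem covers the G\"ollnitz--Gordon fraction and Ramanujan's
octic fraction,
\[
C(q^2,1,q)=1+q+\cfrac{q^2}{1+q^3+\cfrac{q^4}{1+q^5+\dotsb}}\,,\quad
C(q,1,1)-1=1+\cfrac{q}{1+q+\cfrac{q^2}{1+q^2+\dotsb}}\,.
\]
For $b=0$, the threshold $\lambda=1$ is sharp: by~\cite{L,Bu}, the fraction
converges for all $\lambda\in(0,1)$ outside a countable set. We do not treat
nonreal $\lambda$. Neither do we treat the Ramanujan--Selberg and cubic
fractions, whose partial numerators vanish at some points of the unit circle.

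The reason for the divergence is that the matrices $T_n$ keep returning to a
bounded set. For~\eqref{RR}, this set does not depend on $q$.
\begin{theorem}\label{th:T}
Let $\lambda=1$, $b=0$ and $q=e(h)$ with an irrational $h\in(0,1)$. Then, for
all $k\ge1$,
\begin{gather}
\label{est:conv}
\big|\ln\|T_{m_k}\|-\ln\phi\big|\le 12/a_{k+1},\\
\label{est:all}
\ln\|T_n\|\le 6\,(a_1+\dots+a_{k+1}),\qquad 1\le n\le m_{k+1}.
\end{gather}
\end{theorem}
\noindent In particular, if $h$ is badly approximable, then $P_n$ and $Q_n$
grow at most polynomially.

\subsection{Monodromy matrix}
\subsubsection{}\label{sss:adm}
Let $q=e(h)$, $\lambda=e(z_0)$ with $z_0\in i\R$, and $u=-b/\lambda$.
Relation~\eqref{rec} is the restriction to $z_0+h\Z$ of the equation
\begin{equation}\label{eq:A}
Y(z+h)=A(z)Y(z),\qquad A(z)=\begin{pmatrix}1-ue(z)&e(z)\\1&0\end{pmatrix}.
\end{equation}
More precisely,
\begin{equation}\label{prod:A}
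A(z_0+(n-1)h)\cdots A(z_0+h)A(z_0)=T_n\,\diag(1,\lambda).
\end{equation}

We call a pair $(h,u)$ \emph{admissible} if $h>0$ is irrational, $|u|\le1$,
$u\ne1$, and one of the following two conditions holds:
\[
\text{(I)}\quad u=\bar u\,e(h)\ne0;\qquad\qquad\text{(II)}\quad u\in\R.
\]
We call a triple $(h,u,\lambda)$ admissible if, in addition, $\lambda\ge1$ and
$|u|^2\lambda\le1$. The hypotheses of Theorem~\ref{th:C} lead to an admissible
triple. In cases (I) and (II) respectively, we put
\[
G(z)=\begin{pmatrix}1&0\\0&e(z/2)\end{pmatrix},\qquad
G(z)=\begin{pmatrix}\sqrt{1-u}&0\\-ue(z/2)&e(z/2)\end{pmatrix},
\]
and define $M(z)=G(z+h)A(z)G(z)^{-1}$. In these two cases, $M(z)$ equals
\begin{equation}\label{M}
\begin{pmatrix}1-ue(z)&e(\frac z2)\\ e(\frac{z+h}2)&0\end{pmatrix},\qquad
\begin{pmatrix}1&\sqrt{1-u}\;e(\frac z2)\\
\sqrt{1-u}\;e(\frac{z+h}2)&-ue(z+\frac h2)\end{pmatrix}.
\end{equation}
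In both cases, $\det M(z)=-e(z+h/2)$, and
\begin{equation}\label{sym}
G(z+1)=JG(z),\qquad M(z+1)=JM(z)J,\qquad M^\sharp(z+h)=M(z).
\end{equation}
For an admissible triple, one also has
\begin{equation}\label{est:M}
\chi(M(z))\le 6\,e^{2\pi|y-y_0|},\qquad y_0=\im z_0.
\end{equation}
Indeed, let $\rho=|e(z)|=\lambda e^{-2\pi(y-y_0)}$. Bounding the operator norm
by the Hilbert--Schmidt norm, we see that $\chi(M(z))$ is at most
$2/\rho+2+2|u|^2\rho$ in case (I), and at most $1/\rho+4+|u|^2\rho$ in
case~(II). Both $1/\rho$ and $|u|^2\rho$ are bounded by $e^{2\pi|y-y_0|}$.

\subsubsection{}\label{sss:dual}
Let $(h,u)$ be admissible, and let $0<h<1$. If $u\ne0$, we write
\begin{equation}\label{theta}
u=e(\theta),\qquad \im\theta\ge0,\qquad
\re\theta\in\left\{0,\ \tfrac12,\ \tfrac h2,\ \tfrac{1+h}2\right\},\qquad\theta\ne0,
\end{equation}
and put $\tilde u=e(\theta/h)$. If $u=0$, we put $\tilde u=0$.

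The pair $(1/h,\tilde u)$ is again admissible. It is of type (II) if $u=0$ or
$\re\theta\in\{0,h/2\}$, and of type (I) otherwise. As $|\tilde u|=|u|^{1/h}$,
the triple $(1/h,\tilde u,\lambda^{1/h})$ is admissible whenever
$(h,u,\lambda)$ is. We denote by $\tilde A$, $\tilde G$ and $\tilde M$ the
matrices corresponding to $(1/h,\tilde u)$.

The next theorem says that the monodromy matrix has the same form as the
input matrix.
\begin{theorem}\label{th:U}
Let $(h,u)$ be admissible, and let $0<h<1$. There is an entire matrix function
$U$ such that
\begin{gather}
\label{U:eq}
U(z+h)=M(z)\,U(z)\,J,\qquad U(z+1)=J\,U(z)\,\tilde M(z/h)^t,\\
\label{U:unit}
U^\sharp(z)\,U(z)=I.
\end{gather}
In each vertical strip, $\ln\|U(z)\|\le C(1+|y|)$, where $C$ depends on the
strip, $h$ and $u$.
\end{theorem}
\noindent By~\eqref{U:unit}, the matrix $U(iy)$ is unitary for $y\in\R$. This
leads to an estimate with an absolute constant.
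\begin{theorem}\label{th:chi}
Let $(h,u,\lambda)$ be admissible, and let $0<h<1$. Then
\[
\chi(U(z_0+x))\le e^{6|x|/h},\qquad x\in\R.
\]
\end{theorem}

\subsection{The plan of the paper}
In Section~\ref{sec:ren}, we deduce Theorems~\ref{th:RR}--\ref{th:T} from
Theorems~\ref{th:U} and~\ref{th:chi}. In Section~\ref{sec:sol}, we construct an
entire solution to~\eqref{eq:A} and find its monodromy matrix.
Section~\ref{sec:sym} contains the proofs of Theorems~\ref{th:U}
and~\ref{th:chi}. In Section~\ref{sec:sigma}, we list the known properties of
the special function used in Section~\ref{sec:sol}. They are the only
nonelementary facts that we quote in the proofs.

\section{Renormalization and divergence}\label{sec:ren}
\subsection{The renormalization formula}
For an admissible triple and $n\ge0$, we put
\[
\Pi_n=M(z_0+(n-1)h)\cdots M(z_0),\qquad \Pi_0=I,\qquad
\nu_n(h,u,\lambda)=\chi(\Pi_n).
\]
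By~\eqref{prod:A}, for $n\ge1$,
\begin{equation}\label{Pi:T}
\Pi_n=G(z_0+nh)\,T_n\,\diag(1,\lambda)\,G(z_0)^{-1}.
\end{equation}
For real $x$, the matrix $G(z_0+x)G(z_0)^{-1}=\diag(1,e(x/2))$ is unitary.
Therefore $\nu_n$ depends only on $h$ modulo one, and
\begin{equation}\label{T:nu}
\chi(T_n)\le C(\lambda,b)\,\nu_n.
\end{equation}
If $\lambda=1$ and $b=0$, then $|\det T_n|=1$ and $\nu_n=\|T_n\|^2$.

\begin{Pro}\label{pro:ren}
Let $(h,u,\lambda)$ be admissible, $0<h<1$, and let $h_1=\{1/h\}$. For all
integers $m,p\ge0$,
\begin{equation}\label{ineq}
\big|\ln\nu_m(h,u,\lambda)-\ln\nu_p(h_1,\tilde u,\lambda^{1/h})\big|
\le 6\,|mh-p|/h.
\end{equation}
\end{Pro}
\begin{proof}
We compute $U(z_0+mh)$ in two ways. The first equation in~\eqref{U:eq} gives
\[
U(z_0+mh)=\Pi_m\,U(z_0)\,J^m.
\]
Applying the second one $p$ times and using the relation
$\tilde M(z+m)=J^m\tilde M(z)J^m$, we get
\[
U(z_0+mh)=J^p\,U(z_0+mh-p)\,J^m
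\Big[\tilde M\big(\tfrac{z_0-1}h\big)\cdots\tilde M\big(\tfrac{z_0-p}h\big)\Big]^tJ^m.
\]
As $z_0\in i\R$, the last relation in~\eqref{sym}, written for $\tilde M$,
implies that
\[
\tilde M\big(\tfrac{z_0-j-1}h\big)=\tilde M\big(\tfrac{z_0+j}h\big)^*,\qquad j\in\Z.
\]
So the product in the square brackets equals $\tilde\Pi_p^*$, where
$\tilde\Pi_p$ corresponds to the triple $(1/h,\tilde u,\lambda^{1/h})$. We come
to the exact formula
\begin{equation}\label{ren}
\Pi_m=J^p\,U(z_0+mh-p)\,J^m\;\overline{\tilde\Pi_p}\;U(z_0)^{-1}.
\end{equation}
Here $J$ and $U(z_0)$ are unitary. Hence $|\ln\chi(\Pi_m)-\ln\chi(\tilde\Pi_p)|$
is at most $\ln\chi(U(z_0+mh-p))$, and~\eqref{ineq} follows from
Theorem~\ref{th:chi}.
\end{proof}

\subsection{Iterations: proof of Theorem~\ref{th:T}}
We start with an admissible triple $(h_0,u_0,\lambda_0)=(h,u,\lambda)$, where
$0<h<1$, and define the admissible triples
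\[
(h_{j+1},u_{j+1},\lambda_{j+1})=\big(\{1/h_j\},\ \tilde u_j,\ \lambda_j^{1/h_j}\big).
\]
Then $1/h_j=a_{j+1}+h_{j+1}$, and so $h_jh_{j+1}<1/2$.
\begin{Pro}\label{pro:conv}
For all $k\ge1$,
\begin{equation}\label{conv}
\big|\ln\nu_{m_k}(h,u,\lambda)-\ln\nu_1(h_k,u_k,\lambda_k)\big|\le 24/a_{k+1}.
\end{equation}
In particular, $\nu_{m_k}(h,u,\lambda)\le 6e^{24}$.
\end{Pro}
\begin{proof}
We apply the Euclidean algorithm to $m_k$ and $p_k$:
\[
n_0=m_k,\qquad n_1=p_k,\qquad n_{j+2}=n_j-a_{j+1}n_{j+1}.
\]
It ends with $n_k=1$ and $n_{k+1}=0$. The numbers $x_j=n_jh_j-n_{j+1}$ satisfy
$x_{j+1}=-x_j/h_j$ and $x_k=h_k$. Therefore
\[
|x_j|/h_j=h_{j+1}\cdots h_k,\qquad 0\le j\le k-1.
\]
For these $j$, we use~\eqref{ineq} for the $j$th triple with $m=n_j$ and
$p=n_{j+1}$, and add the results. The left-hand side of~\eqref{conv} is bounded by
\[
6\sum_{j=0}^{k-1}h_{j+1}\cdots h_k\le
6h_k\big(1+1+\tfrac12+\tfrac12+\tfrac14+\tfrac14+\dotsb\big)=24h_k\le24/a_{k+1}.
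\]
Finally, $\nu_1\le6$ by~\eqref{est:M}.
\end{proof}

Now let $\lambda=1$ and $u=0$. Then $\lambda_j=1$ and $u_j=0$ for all $j$, and
\[
\nu_1(h_k,0,1)=\chi\begin{pmatrix}1&1\\1&0\end{pmatrix}=\phi^2.
\]
As $\nu_n=\|T_n\|^2$, estimate~\eqref{conv} turns into~\eqref{est:conv}.

To prove~\eqref{est:all}, we put $n_0=n$ and $n_{j+1}=[n_jh_j]$, where
$[\cdot]$ is the integer part. Since $h_0\cdots h_k=|m_kh-p_k|<1/m_{k+1}$, we
have $n_{k+1}=0$. Now~\eqref{ineq} gives
\[
2\ln\|T_n\|=\ln\nu_n\le6\sum_{j=0}^k\frac1{h_j}\le12\,(a_1+\dots+a_{k+1}).
\]
Theorem~\ref{th:T} is proved.\qed

\subsection{Divergence: proof of Theorems~\ref{th:RR} and~\ref{th:C}}
We write $q=e(h)$ with $0<h<1$. By Proposition~\ref{pro:conv}
and~\eqref{T:nu}, the sequence $\chi(T_{m_k})$ is bounded.

The M\"obius map $S_{n-1}$ has the matrix $T_n^t$. So
\[
d\big(S_{n-1}(v),S_{n-1}(v')\big)\ge d(v,v')/\chi(T_n)
\]
for all $v$ and $v'$. Taking $n=m_k$, we see that the fraction does not
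converge in the general sense.

Let us turn to the limit points. Along a subsequence, $T_{m_k}/\|T_{m_k}\|$
tends to an invertible matrix $L$. We fix $n\ge1$. One has
\[
T_{m_k+n}=A(z_0+(m_k+n-1)h)\cdots A(z_0+m_kh)\,T_{m_k},\qquad e(m_kh)\to1.
\]
Hence, by~\eqref{prod:A}, along the same subsequence,
\[
T_{m_k+n}/\|T_{m_k}\|\to T_n\,\diag(1,\lambda)\,L.
\]
Comparing the first rows, we see that there is a M\"obius map $g$ such that all
the points $g(C_n)$, $n\ge0$, are limit points of the approximants.

It remains to check that $C_n$ takes infinitely many values. The points
$C_{n+1}$, $C_n$, $C_{n-1}$ and $C_{n-2}$ are the images under $S_n$ of
\[
\frac{\lambda q^{n+1}}{1+bq^{n+1}},\qquad 0,\qquad\infty,\qquad-(1+bq^n).
\]
So, for large $n$, one of their cross-ratios equals
$-\lambda q^{n+1}/((1+bq^n)(1+bq^{n+1}))$. This is a nonconstant rational
function of $q^n$, and it takes infinitely many values. The proof is
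complete.\qed

\section{An entire solution and its monodromy matrix}\label{sec:sol}
In this section, $(h,u)$ is admissible, $0<h<1$, and $c=(1+h)/2$.
\begin{Pro}\label{pro:psi}
There is an entire function $\psi$ such that
\begin{align}
\label{psi:h}
\psi(z+h)-\psi(z)&=e(z)\,\big(\psi(z-h)-u\psi(z)\big),\\
\label{psi:1}
\psi(z+1)-\psi(z)&=e(z/h)\,\big(\psi(z-1)-\tilde u\psi(z)\big).
\end{align}
In each vertical strip, $\ln|\psi(z)|\le C(1+|y|)$. Moreover, $\psi(iy)$ has a
nonzero limit as $y\to+\infty$.
\end{Pro}

\subsection{Integral representation}
Let $s$ be the function described in Section~\ref{sec:sigma}, and let $\theta$
be as in~\eqref{theta}. We put
\[
V(k)=g(k)\,\frac{s(k)}{s(k+1+h-\theta)},\qquad
g(k)=e^{-\pi i(k^2+(1+h)k)/h}.
\]
If $u=0$, we omit the denominator, and everything below that involves $\theta$.

The poles of $V$ lie on the rays $(-\infty,0]$ and $\theta+[0,\infty)$. The
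pole at zero is simple, because $s(1+h-\theta)$ is finite and nonzero.

We write $k=r+i\kappa$. By~\eqref{s:as}, uniformly for bounded $r$,
\[
\ln|V(k)|=\tfrac{2\pi}h(r+c)\kappa+O(1),\qquad\kappa\to-\infty.
\]
As $\kappa\to+\infty$, the same formula holds with $r+c$ replaced by
$r-c+\re\theta$ if $u\ne0$, and by $2r$ if $u=0$. Since $\re\theta\le c$, in
both cases
\[
\ln|V(k)|\le\tfrac{2\pi}h\,r\kappa+O(1),\qquad r\le0,\quad\kappa\to+\infty.
\]
Furthermore, $|e(-zk/h)|=e^{2\pi(x\kappa+yr)/h}$. Thus the function
$e(-zk/h)V(k)$ decays exponentially
\begin{equation}\label{decay}
\begin{aligned}
&\text{as }\kappa\to-\infty&&\text{if }\ x+r+c>0,\\
&\text{as }\kappa\to+\infty&&\text{if }\ r\le0\ \text{ and }\ x+r<0.
\end{aligned}
\end{equation}

We fix $\delta>0$ such that $\delta<\re\theta+\im\theta$. For $X>0$ and
$R>X+\delta+2$, let $\Gamma$ be the following contour. It comes from $-i\infty$
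along the line $r=R$, follows the line $r+\kappa=\delta$ from $r=R$ to $r=-R$,
and goes to $+i\infty$ along the line $r=-R$. The ray $(-\infty,0]$ is to the
left of $\Gamma$, and the ray $\theta+[0,\infty)$ is to the right. We define
\begin{equation}\label{psi}
\psi(z)=\int_\Gamma e(-zk/h)\,V(k)\,dk,\qquad|x|\le X.
\end{equation}
By~\eqref{decay}, the integral converges and does not depend on $R$. So $\psi$
is entire. As $|r|\le R$ on $\Gamma$, we have
$|\psi(z)|\le Ce^{2\pi R|y|/h}$ for $|x|\le X$.

Let $z=iy$. By~\eqref{decay}, we can deform $\Gamma$ to the line $r=-h/2$. In
doing so, we cross only the pole at zero. Therefore
\[
\psi(iy)=2\pi i\,{\rm res}_{k=0}V+O(e^{-\pi y}),\qquad y\to+\infty,
\]
and the limit is nonzero.

\subsection{Difference equations}
One has
\[
g(k+h)=-e(-k-h)\,g(k),\qquad g(k+1)=-e(-(k+1)/h)\,g(k).
\]
Together with~\eqref{s:eq}, this gives
\begin{align*}
(e(-k)-1)\,V(k)&=(e(k+h)-u)\,V(k+h),\\
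(e(-k/h)-1)\,V(k)&=(e((k+1)/h)-\tilde u)\,V(k+1).
\end{align*}
The first relation and the change of variable $k\mapsto k-h$ imply that
\[
\psi(z+h)-\psi(z)=e(z)\int_{\Gamma+h}e(-zk/h)\,(e(k)-u)\,V(k)\,dk.
\]
By~\eqref{s:eq}, we have $(e(k)-u)V(k)=e(k)g(k)s(k)/s(k+1-\theta)$. The poles of
this function lie on $(-\infty,0]$ and on $\theta+h+[0,\infty)$, so there are
none between $\Gamma$ and $\Gamma+h$. Moving the contour back to $\Gamma$, we
get~\eqref{psi:h}.

Equation~\eqref{psi:1} follows in the same way from the second relation. In
this case $(e(k/h)-\tilde u)V(k)=e(k/h)g(k)s(k)/s(k+h-\theta)$, and this
function has no poles between $\Gamma$ and $\Gamma+1$.
Proposition~\ref{pro:psi} is proved.\qed

\subsection{The monodromy matrix}\label{ss:mm}
We put
\[
\Psi(z)=\begin{pmatrix}\psi(z)&\psi(z-1)\\ \psi(z-h)&\psi(z-1-h)\end{pmatrix}.
\]
The coefficients of~\eqref{psi:h} are $1$-periodic, and those
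of~\eqref{psi:1} are $h$-periodic. Hence
\[
\Psi(z+h)=A(z)\,\Psi(z),\qquad\Psi(z+1)=\Psi(z)\,\tilde A(z/h)^t.
\]
Now we define
\begin{equation}\label{U}
U(z)=G(z)\,\Psi(z)\,\tilde G(z/h)^t.
\end{equation}
Using the definitions of $M$ and $\tilde M$ and the first relation
in~\eqref{sym}, we see that $U$ satisfies~\eqref{U:eq}. It also satisfies the
growth estimate from Theorem~\ref{th:U}, and $U(iy)\ne0$ for large $y>0$.

\section{Symmetries and estimates of the fundamental solution}\label{sec:sym}
\subsection{Irreducibility}
We note that $u\notin\{e(nh):n\in\Z\}$ for any admissible pair $(h,u)$. Indeed,
let $u=e(nh)$. In case (I), this gives $(2n-1)h\in\Z$, which is impossible. In
case (II), it gives $2nh\in\Z$, and so $u=1$, which is excluded.
\begin{lemma}\label{le:irr}
Assume that $q\ne0$ is not a root of unity and that $u\notin\{q^n:n\in\Z\}$. Let
$K(w)$ be a matrix whose entries are Laurent polynomials in $w$. If
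\[
K(qw)\,B(w)=B(w)\,K(w),\qquad B(w)=\begin{pmatrix}1-uw&w\\1&0\end{pmatrix},
\]
then $K$ is a constant multiple of the identity matrix.
\end{lemma}
\begin{proof}
The trace and the determinant of $K$ are invariant under $w\mapsto qw$, and so
they are constant. Let $\mu$ be an eigenvalue of $K$, and assume that
$K\not\equiv\mu I$. Then the kernel of $K-\mu I$ is a line $\ell(w)$ that
depends rationally on $w$, and $B(w)\ell(w)=\ell(qw)$. Neither coordinate axis
has this property. So $\ell(w)$ is spanned by $(v(w),1)^t$, where
$v\not\equiv0$ is a rational function, and
\[
v(qw)=1-uw+w/v(w).
\]
This equation shows that $v$ has a zero of order $j$ at $w_0\ne0$ if and only if
it has a pole of order $j$ at $qw_0$. Hence $v(w)=\gamma w^lf(w)/f(w/q)$, where
$\gamma\ne0$, $l\in\Z$, and $f$ is a polynomial of some degree $n$ with
$f(0)\ne0$. The equation takes the form
\[
\gamma^2q^lw^{2l}f(qw)=\gamma(1-uw)\,w^lf(w)+wf(w/q).
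\]
Comparing the terms of the lowest order, we find that either $l=0$ and
$\gamma=1$, or $l=1$ and $\gamma=-1$. Comparing the terms of the highest order,
we get $u=q^{-n}$ in the first case and $u=q^{n+1}$ in the second. Both
contradict the hypothesis.
\end{proof}

\subsection{Unitarity: proof of Theorem~\ref{th:U}}
Let $U$ be defined by~\eqref{U}, and let $N=U^\sharp U$. In view of
Section~\ref{ss:mm}, it suffices to prove that $N$ is a positive constant
multiple of $I$. Then one divides $U$ by the square root of this constant.

We apply the operation $\sharp$ to~\eqref{U:eq} and use the last relation
in~\eqref{sym} for $M$ and for $\tilde M$. This gives
\[
U^\sharp(z)=J\,U^\sharp(z+h)\,M(z),\qquad
U^\sharp(z)=\tilde M(z/h)^t\,U^\sharp(z+1)\,J.
\]
These formulas and~\eqref{U:eq} imply that
\begin{equation}\label{N}
N(z+h)=JN(z)J,\qquad\tilde M(z/h)^t\,N(z+1)=N(z)\,\tilde M(z/h)^t.
\end{equation}
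Consider the entire function
\[
K(\xi)=\tilde G(\xi)^{-1}\,N(h\xi)^t\,\tilde G(\xi).
\]
By the first relation in~\eqref{N}, it is $1$-periodic. In the strip
$0\le\re\xi\le1$, it grows at most exponentially. So it is a Laurent polynomial
in $e(\xi)$. Transposing the second relation in~\eqref{N}, we get
\[
K(\xi+1/h)\,\tilde A(\xi)=\tilde A(\xi)\,K(\xi).
\]
As $(1/h,\tilde u)$ is admissible, we can apply Lemma~\ref{le:irr} with
$q=e(1/h)$ and $\tilde u$ in place of $u$. Thus $K=\mu I$ and $N=\mu I$ with a
constant $\mu$. Finally, $N(iy)=U(iy)^*U(iy)$, and $U(iy)\ne0$ for large $y$.
Therefore $\mu>0$.\qed

\subsection{A uniform estimate: proof of Theorem~\ref{th:chi}}
By~\eqref{U:unit}, the inverse $U^{-1}=U^\sharp$ is entire and satisfies the
same growth estimate as $U$. So the function
\[
F(z)=\ln\chi(U(z))=\ln\|U(z)\|+\ln\|U(z)^{-1}\|
\]
is continuous and subharmonic, and it is $O(1+|y|)$ in vertical strips. As
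$U(iy)$ is unitary, $F(iy)=0$. Furthermore, by~\eqref{U:eq},
\[
U(iy+h)=M(iy)\,U(iy)\,J,\qquad U(iy-h)=M(iy-h)^{-1}\,U(iy)\,J.
\]
Hence~\eqref{est:M} implies that
\[
F(iy\pm h)\le\ln6+2\pi|y-y_0|\le\ln6+\pi+\pi(y-y_0)^2.
\]
The function
\[
\Phi(z)=\frac{|x|}h\Big(\ln6+\pi+\pi(y-y_0)^2+\frac\pi3\,(h^2-x^2)\Big)
\]
is harmonic in each of the strips $0<\pm x<h$, and $F\le\Phi$ on their
boundaries. The difference $F-\Phi$ grows at most polynomially there. By the
Phragm\'en--Lindel\"of principle, $F\le\Phi$ for $|x|\le h$. Taking $y=y_0$, we get
\[
F(z_0+x)\le\frac{|x|}h\Big(\ln6+\frac{4\pi}3\Big)\le\frac{6|x|}h,\qquad|x|\le h.
\]
On the line $y=y_0$, equation~\eqref{U:eq} and estimate~\eqref{est:M} show that
a shift by $\pm h$ changes $F$ by at most $\ln6<6$. So the estimate extends to
all real $x$.\qed

\section{A trigonometric analog of the Gamma function}\label{sec:sigma}
Let $0<h<1$ and $c=(1+h)/2$. We put
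\[
s(k)=\sigma_{\pi h}(2\pi k-\pi-\pi h),
\]
where $\sigma_a$ is the function studied in~\cite{BF} and in the last section
of~\cite{F}. Up to a change of variable, it is Faddeev's quantum
dilogarithm~\cite{Fa}. In terms of $s$, the properties that we need are the
following.

\subsection{Functional equations}
The function $s$ is meromorphic, and
\begin{equation}\label{s:eq}
s(k+h)=(1-e(-k))\,s(k),\qquad s(k+1)=(1-e(-k/h))\,s(k).
\end{equation}

\subsection{Zeros and poles}
The poles of $s$ are the points $-j-lh$, and its zeros are the points
$1+h+j+lh$, where $j,l=0,1,2,\dots$. The pole at zero is simple.

\subsection{Asymptotics}
One has
\begin{equation}\label{s:as}
s(k)=(1+o(1))\cdot
\begin{cases}
1,&\im k\to-\infty,\\[1mm]
e^{-\frac{\pi i}h(k-c)^2+\frac{\pi i}{12}\left(h+\frac1h\right)},&\im k\to+\infty.
\end{cases}
\end{equation}
These representations are uniform in the strip $0<\re k<1+h$.
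By~\eqref{s:eq}, they are then uniform in any vertical strip.

\end{document}
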